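\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\sS}{\mathscr S}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ri}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator*{\Av}{Av}
\renewcommand{\Re}{\operatorname{Re}}

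\title{Conformal invariance and Virasoro symmetry\\ of the critical $\Phi^4_2$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Summary}
We study the $\Phi^4_2$ Euclidean quantum field theory at its critical point. We prove that every large scale limit of the field is non-Gaussian and conformally covariant, and that the two-point function decays as $r^{-4h+o(1)}$, where $h>0$ belongs to the Kac table of a unitary Virasoro minimal model. In particular, the critical theory satisfies the clustering axiom. For an arbitrary polynomial $P$ we prove that the stress tensor of every clustering $P(\Phi)_2$ state converges at large scales to a Virasoro field with central charge $1-6/(m(m+1))$, for an integer $m\ge2$. The proofs use neither a small parameter nor exact solvability. We do not prove that the critical $\Phi^4_2$ model selects the Ising values $m=3$, $h=1/16$.

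\section{Introduction and the main result}
The $P(\Phi)_2$ models can be constructed at every value of the coupling constant. The recent construction by stochastic quantization on large spheres~\cite{DDJ,Ja} gives the Osterwalder--Schrader axioms apart from clustering, and leaves the behaviour at long distances open. This behaviour is least understood at a critical point, where the correlation length is infinite and no expansion is available.

Let us recall the expected picture in heuristic terms. A scaling limit of a critical model should be a conformal field theory~\cite{BPZ}. The central charge of a scalar field equals one at short distances and decreases under the renormalization group~\cite{Za86a}. Unitary theories with central charge below one are the minimal models, whose exponents are listed in the Kac tables~\cite{FQS}. Hence critical $P(\Phi)_2$ models should be described by minimal models, as in Zamolodchikov's Landau--Ginzburg conjecture~\cite{Za86b}.

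There are three obstacles to a proof. The monotonicity of the central charge controls only the two-point function of the stress tensor, whereas one needs all its correlation functions, uniformly in the scale. Subsequential limits of the field need not be scale invariant. Finally, they could be constant in space, because of long range order or of very slow decay.

We overcome the first obstacle by restricting the theory to a light ray. There the derivative of the interacting field is exactly a free current, and this gives operator bounds which hold at all scales. Scale invariance is then deduced from the discreteness of the Kac table. To exclude constant limits, we show that slow decay would produce a current of conformal weight one, which is incompatible with positivity when the central charge is below one.

\subsection*{Review of the literature}
\begin{itemize}
\item[$\blacksquare$] Glimm, Jaffe and Spencer proved the mass gap at weak coupling~\cite{GJS74} and the phase transition of $\Phi^4_2$~\cite{GJS75}. Glimm and Jaffe~\cite{GJ74} and McBryan and Rosen~\cite{MR} studied the existence of the critical point and bounded critical exponents by correlation inequalities.
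\item[$\blacksquare$] Bauerschmidt and Dagallier~\cite{BD}, and these authors with Weber~\cite{BDW}, obtained log-Sobolev inequalities and uniqueness whenever the susceptibility is finite. This excludes the critical point.
\item[$\blacksquare$] Chelkak, Hongler and Izyurov~\cite{CHI} and Camia, Garban and Newman~\cite{CGN} proved conformal covariance of the planar Ising spin field. Further results concern small perturbations of the Ising model~\cite{GGM,OAI} or other solvable models~\cite{DKLM}. We know of no earlier result of this kind for $\Phi^4_2$.
\item[$\blacksquare$] L\"uscher and Mack~\cite{LM} and Polchinski~\cite{Po} derived Virasoro or conformal symmetry from scale invariance, assuming a suitable stress tensor. Sec.~\ref{sec:vir} adapts the argument of~\cite{LM}. The sum rule and the spectral form of the $c$-theorem which we establish for $P(\Phi)_2$ were found by Cardy~\cite{Ca} and by Cappelli, Friedan and Latorre~\cite{CFL}.
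\item[$\blacksquare$] Restriction to a light ray is the idea behind light-front quantization, see e.g.~\cite{Sc}. The limit~\eqref{eq:waves} below is an instance of Buchholz's asymptotic waves~\cite{Bu}, developed by Dybalski and Tanimoto~\cite{DT}.
\end{itemize}

\subsection*{$P(\Phi)_2$ states and the main result}
Let $P$ be a real polynomial of even degree $n\ge4$ with leading coefficient $1/n$, and let $U(\tau):=\tau^2/2+P(\tau)$. Wick ordering refers to the covariance $C_0:=(1-\Delta)^{-1}$. We identify $\bR^2$ with $\bC$, so that $\Delta=4\pa\bp$.

\begin{dfn}\label{def:state}
A \emph{$P(\Phi)_2$ state} is a probability measure on $\sS'(\bR^2)$, with expectation $\la\,\cdot\,\ra$, which has the following properties.
\begin{itemize}
\item[(S1)] It is Euclidean invariant and reflection positive, and $\la\e^{\phi(f)}\ra\le\exp(C\|f\|_1+C\|f\|_2^2)$.
\item[(S2)] The moments $W_k(x_1,\dots,x_k):=\la\wick{\phi(x_1)\cdots\phi(x_k)}\ra$ are bounded continuous functions.
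\item[(S3)] For $X=\phi(x_1)\cdots\phi(x_k)$, with $X_i$ denoting $X$ without its $i$-th factor,
\[
-\Delta_y\la\phi(y)X\ra+\la\wick{U'(\phi(y))}X\ra=\textstyle\sum_i\delta(y-x_i)\la X_i\ra .
\]
\end{itemize}
Expectations of products of Wick monomials are defined by Wick's rule, as finite sums of products of covariances and one function $W_k$.
\end{dfn}

The usual half-Dirichlet infinite volume limits are examples, see Remark~\ref{rem:quartic}. Let $\Av_{|\zeta|=\eps}$ denote the mean over a circle. We shall show that the stress tensor
\begin{equation}\label{eq:defT}
T(x):=-2\pi\lim_{\eps\to0}\Av_{|\zeta|=\eps}\pa\phi(x-\zeta/2)\,\pa\phi(x+\zeta/2)
\end{equation}
and its complex conjugate $\bar T$ exist inside correlation functions. The trace is proportional to $\Theta:=\wick{(U+U''/8\pi)(\phi)}$. For integers $m\ge2$ put
\[
c_m:=1-\frac6{m(m+1)},\qquad
\cK_m:=\Big\{\frac{(r(m+1)-sm)^2-1}{4m(m+1)}\;:\;1\le r<m,\ 1\le s\le m\Big\}.
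\]

\begin{thm}\label{thm:A}
For every clustering $P(\Phi)_2$ state there is an integer $m\ge2$ such that
\begin{equation}\label{eq:sumrule}
1-12\pi\int_{\bR^2}|x|^2\big(\la\Theta(0)\Theta(x)\ra-\la\Theta(0)\ra^2\big)\,\rd x=c_m .
\end{equation}
As $L\to\infty$, the joint correlation functions of $L^2T(Lz)$ and $L^2\bar T(Lz)$ at distinct points converge to the vacuum correlation functions of two commuting Virasoro fields with central charge $c_m$.
\end{thm}

Now let $P(\tau)=\tau^4/4+a\tau^2/2$. Let $\mu_a$ be the half-Dirichlet state, $G_a(|x|)$ its two-point function and $\chi(a):=\int G_a(|x|)\,\rd x$. The critical point is $a_c:=\inf\{a:\chi(a)<\infty\}$. We write $G:=G_{a_c}$ and
\[
\sigma_L(x):=G(L)^{-1/2}\phi(Lx),\qquad \phi\sim\mu_{a_c}.
\]

\begin{thm}\label{thm:B}
The critical measure $\mu_{a_c}$ has the following properties.
\begin{itemize}
\item[(A)] It is clustering, and its integer $m$ from Thm.~\ref{thm:A} satisfies $m\ge3$.
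\item[(B)] There is $h\in\cK_m$ with $0<h\le1/4$ such that $G(Lr)/G(L)\to r^{-4h}$ as $L\to\infty$, for all $r>0$.
\item[(C)] The laws of $\sigma_L$, $L\ge1$, are tight on $\sS'(\bR^2)$. Every accumulation point as $L\to\infty$ is non-Gaussian. Its Schwinger functions satisfy
\begin{equation}\label{eq:mob}
S_k(x_1,\dots,x_k)=S_k(f(x_1),\dots,f(x_k))\prod_{i=1}^k|f'(x_i)|^{2h}
\end{equation}
for all M\"obius maps $f$ and all distinct points with $f(x_i)\ne\infty$.
\item[(D)] Along any sequence of scales realizing this accumulation point, at distinct points,
\begin{equation}\label{eq:confward}
\la L^2T(Lz)\,\sigma_L(x_1)\cdots\sigma_L(x_k)\ra\to\sum_{i=1}^k\Big(\frac h{(z-x_i)^2}+\frac{\pa_{x_i}}{z-x_i}\Big)S_k(x_1,\dots,x_k).
\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
Universality predicts $m=3$ and $h=1/16$. Our argument does not determine $m$ and $h$. Nor does it show that $S_k$, $k\ge4$, is independent of the accumulation point. We make no claim that the accumulation points of~\cite{DDJ,Ja} coincide with $\mu_a$.
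\end{rem}

\begin{proof}[Proof of Thms.~\ref{thm:A} and~\ref{thm:B}]
Thm.~\ref{thm:A} is proved in Sec.~\ref{sec:vir}. Clustering of $\mu_{a_c}$ is part of Prop.~\ref{prop:decay}. The rest of Thm.~\ref{thm:B} follows from Props.~\ref{prop:power}, \ref{prop:conf} and~\ref{prop:nongauss}.
\end{proof}

\subsection*{Plan of the paper}
Sec.~\ref{sec:prel} collects known results. In Sec.~\ref{sec:T} we construct the stress tensor and prove scale independent bounds on it. In Sec.~\ref{sec:vir} we identify its scaling limit. Sec.~\ref{sec:decay} excludes slow decay at the critical point, and Sec.~\ref{sec:scaling} treats the scaling limit of the field. The Ward identity is derived in Appendix~\ref{app:ward}.

\section{Preliminaries}\label{sec:prel}
In this section we fix the Hilbert space setting and state the results which we take from the literature. The time coordinate is $\Re z$. A \emph{frame} is a coordinate system obtained by a rotation and a translation.

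\subsection{Correlation functions}
\begin{lem}\label{lem:C1}
The functions $W_k$ are continuously differentiable.
\end{lem}
\begin{proof}
By (S3), $(1-\Delta_y)W_{k+1}(y,x)=-\la\wick{P'(\phi(y))}\,\wick{\phi(x_1)\cdots\phi(x_k)}\ra$. The right side is a sum of products of covariances $C_0(y-x_i)$ and bounded continuous functions. Convolve it with $\nabla C_0\in L_1\cap L_{3/2}$ and use that $C_0\in L_p$ for all $p<\infty$.
\end{proof}

\begin{rem}\label{rem:OS}
The following facts are standard, see~\cite{OS} and~\cite[Ch.~19]{GJ}.
\begin{itemize}
\item[(A)] Property (S1) gives a Hilbert space $\cH$, a vacuum $\Omega$, commuting light-cone momenta $Q,\bar Q\ge0$, the Hamiltonian $H=Q+\bar Q$, and unitary boosts which fix $\Omega$ and send $(Q,\bar Q)$ to $(\lambda Q,\bar Q/\lambda)$. Clustering means $\ker H=\bC\Omega$. A product $X$ of fields at distinct points with positive time defines a vector $X\Omega$ with $\|X\Omega\|^2=\la X^*X\ra$. Here $X^*$ is the complex conjugate of $X$, reflected by $z\mapsto-\bar z$. By a change of frame we obtain the norm of $X$ \emph{relative to} any line which has $X$ on one side.
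\item[(B)] By the $\phi$-bound, $\e^{-tH}\phi(0)\e^{-tH}$ is bounded for $t>0$. Thus every derivative $A$ of $\phi$ is a form on $\cD:=\bigcup_{t>0}\e^{-tH}\cH$. A boost multiplies a field of spin $s$ by $\lambda^s$. Put $A(z,\tilde z):=\e^{-zQ-\tilde z\bar Q}A\,\e^{zQ+\tilde z\bar Q}$. For $\Re z_1<\dots<\Re z_k$ and $\tilde z_i=\bar z_i$,
\begin{equation}\label{eq:op}
\la A_1(z_1)\cdots A_k(z_k)\ra=\la\Omega,A_1(z_1,\tilde z_1)\cdots A_k(z_k,\tilde z_k)\Omega\ra .
\end{equation}
The right side is holomorphic as long as $\Re z_i$ and $\Re\tilde z_i$ both increase with $i$. If the points have mutual distances at least $D$, some frame has time gaps at least $D/C_k$. Hence correlation functions are holomorphic in a complex neighbourhood of size comparable to $D$.
\item[(C)] Suppose that a family of reflection positive, Euclidean invariant Schwinger functions obeys, for each $k$, a uniform bound $|S_k|\le C_k\min(D,1)^{-p_k}$. Then it is uniformly bounded on a complex neighbourhood of each configuration of distinct points. The same holds for the vectors $X\Omega$.
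\end{itemize}
\end{rem}

\emph{Rescaling} a state by $L$ replaces $\phi(x),Q,\bar Q$ by $\phi(Lx),LQ,L\bar Q$, and $T(x),\Theta(x)$ by $L^2T(Lx),L^2\Theta(Lx)$. Limits over sequences of rescaled states are taken along an arbitrary free ultrafilter. Limits of bounded sequences of vectors lie in the Hilbert space ultraproduct. A family of functions is \emph{uniformly analytic} if it is bounded on a complex neighbourhood of each point. Such a family converges locally uniformly, with all derivatives, to a real-analytic function.

\begin{rem}\label{rem:quartic}
We use the following facts about the quartic model.
\begin{itemize}
\item[(A)] $\mu_a$ is an even $P(\Phi)_2$ state, and each $\|W_k\|_\infty$ is locally bounded in $a$. Indeed, \cite[Chs.~11,~12]{GJ} gives (S1), integration by parts, and exponential bounds on $\wick{\phi^j}(f)$, $j<4$, in terms of $\|f\|_1$ and $\|f\|_{4/(4-j)}$. Repeated integration by parts writes $W_k$ as a finite sum of expectations of products of such Wick powers, each $f$ being a product of translates of $C_0$. This gives (S2).
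\item[(B)] The Schwinger functions are non-negative, and increase to those of $\mu_{a_c}$ as $a\downarrow a_c$ (Griffiths inequalities). They are bounded above by the sum over pairings of products of $G_a$~\cite{Ne}. The truncated four-point function lies between $-6\int\prod_iG_a(|x_i-y|)\,\rd y$ and $0$~\cite{BFS}.
\item[(C)] $a_c$ is finite~\cite{GJS74,GJS75} and $\chi(a_c)=\infty$, cf.~\cite[Ch.~17]{GJ}. The latter holds because the Lebowitz inequality gives $|\pa_a\chi|\le\chi^2$ in finite volume, so that $1/\chi$ is continuous.
\item[(D)] If $G_a(r)\to0$ as $r\to\infty$, then $\mu_a$ is clustering~\cite{Si}.
\end{itemize}
\end{rem}

\subsection{Complex analysis}
\begin{lem}\label{lem:complex}
\begin{itemize}
\item[(A)] Let $f$ be holomorphic on a disc of radius $\delta$. Suppose $|f(\theta)|\le M\operatorname{dist}(\Re\theta,\Sigma)^{-p}$, where $\Sigma\subset\bR$ has at most $N$ points. Then $|f|\le C_{N,p}M\delta^{-p}$ on the concentric disc of radius $\delta/2$.
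\item[(B)] Let $\psi$ be a Hilbert space valued function on an open set of real or complex points of a product $V$ of half-planes. If $\la\psi(z'),\psi(z)\ra$ extends to $V\times V$ holomorphically in $(\bar z',z)$, then $\psi$ extends holomorphically to $V$.
\end{itemize}
\end{lem}
\begin{proof}
For (A), apply the sub-mean value inequality on discs to $\log|f|$. For (B), the Cauchy estimates for the kernel show that the Taylor series of $\psi$ converges in norm on every polydisc in $V$. One then re-expands.
\end{proof}

\subsection{Virasoro modules}
A \emph{Virasoro family} with central charge $c$ is a sequence of symmetric rational functions $F_k(z_1,\dots,z_k)$, $k\ge0$, thought of as correlations with $k$ insertions of $T$, whose singularities on the diagonals are given by
\begin{equation}\label{eq:OPE}
T(z)T(w)=\frac{c/2}{(z-w)^4}+\frac{2T(w)}{(z-w)^2}+\frac{\pa T(w)}{z-w}+\text{regular}.
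\end{equation}
Further poles are allowed at finitely many fixed points, with orders bounded independently of $k$. At such a point $x$ put $(L_pF)_k:=\Res_{z=x}(z-x)^{p+1}F_{k+1}(z,\,\cdot\,)$. The usual contour argument shows that $F$ generates a Virasoro module. This module is \emph{smooth}: each vector is annihilated by $L_p$ for large $p$. A \emph{null field} is a linear combination of normally ordered products of derivatives of $T$ which vanishes in all vacuum correlation functions.

\begin{thm}\label{thm:vir}
\begin{itemize}
\item[(A)] \cite{FQS} If $0\le c<1$ and the invariant form on the vacuum module is positive semidefinite, then $c=c_m$ for some $m\ge2$.
\item[(B)] \cite{Wa,DLM} A smooth module with central charge $c_m$ on which all null fields vanish is a direct sum of irreducible highest weight modules with weights in $\cK_m$.
\end{itemize}
\end{thm}
In the situation of Item~(B), $L_0$ is diagonalizable with eigenvalues in $\cK_m+\bN_0$, and $L_0v=0$ implies $L_{-1}v=0$.

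\section{Stress tensor}\label{sec:T}
Here we work with an arbitrary $P(\Phi)_2$ state. The constants in Sec.~\ref{sec:ray} are absolute. In particular, they are unaffected by rescaling.

\subsection{Restriction to a light ray}\label{sec:ray}
Let $J:=\ri\pa\phi$ and $\tilde J:=\ri\bp\phi$. These are symmetric forms of spin $1$ and $-1$.

\begin{lem}\label{lem:J}
For real $f\in C_c^\infty(\bR)$ one has $\int f(u)J(\ri u,0)\,\rd u\le Q+\frac12\|f\|_2^2$ on $\cD$. Moreover, $\|\e^{-tQ}J\e^{-tQ}\|\le C/t$.
\end{lem}
\begin{proof}
We first derive the familiar bound on the canonical momentum. Let $F$ be a polynomial in smeared fields at positive times, $F_t$ its time translate, $Y_t:=F^*F_t$ and $\psi:=F\Omega$. For real $g\in C^\infty_c(\bR)$ put $\phi_t(g):=\int g(u)\phi(t+\ri u)\,\rd u$ and $D_t:=\phi_t(g)-\phi_0(g)$. The free variance of $D_t$ is $t\|g\|_2^2+O(t^2)$. Mixed differences of a $C^1$ function in two or more variables are $o(t)$. Thus Wick's rule and Lemma~\ref{lem:C1} give
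\[
\la Y_tD_t^2\ra=t\|g\|_2^2\|\psi\|^2+o(t),\qquad\la|Y_t|^2D_t^2\ra=O(t),\qquad\la D_t^4\ra=o(t).
\]
Hence $\la|Y_t||D_t|^3\ra=o(t)$. Applying $\e^{-tH}\le1$ to the vector $\e^{\ri\phi_0(g)}F\Omega$ gives $\la Y_t\e^{\ri D_t}\ra\le\|\psi\|^2$. The terms of order $t$ yield
\[
\int g(u)(J+\tilde J)(\ri u,-\ri u)\,\rd u\le H+\tfrac12\|g\|^2_2,
\]
and this extends to $\cD$ by density. We boost by $\lambda$, take $g(u)=\lambda f(\lambda u)$ and divide by $\lambda$:
\[
\int f(u)(J+\lambda^{-2}\tilde J)(\ri u,-\ri u/\lambda^2)\,\rd u\le Q+\lambda^{-2}\bar Q+\tfrac12\|f\|_2^2 .
\]
The first claim follows as $\lambda\to\infty$. It says that $u\mapsto\la\psi,J(\ri u,0)\psi\ra$ has squared $L_2$-norm at most $2\la\psi,Q\psi\ra\|\psi\|^2$. Let $k(u)$ be a matrix element of $\e^{-tQ}J(\ri u,0)\e^{-tQ}$ between unit vectors. By polarization, $\|k\|_2\le Ct^{-1/2}$ and $\|k'\|_2\le Ct^{-3/2}$. Now use $|k(0)|^2\le2\|k\|_2\|k'\|_2$.
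\end{proof}

The next lemma moves a Euclidean point splitting onto the light ray. We apply it first to $J$ and later to $T$.

\begin{lem}\label{lem:split}
Let $A$ be a field of spin $s\in\{1,2\}$ with the properties in Remark~\ref{rem:OS}~(B), such that $\|\e^{-tQ}A\e^{-tQ}\|\le Ct^{-s}$. For $0<\eps<t/4$ the function
\[
B_\eps(\zeta):=\e^{-tH}A\big(-\tfrac\zeta2,-\tfrac{\eps^2}{2\zeta}\big)\,A\big(\tfrac\zeta2,\tfrac{\eps^2}{2\zeta}\big)\,\e^{-tH},\qquad\Re\zeta>0,
\]
extends to an even holomorphic function on $\eps/2<|\zeta|<t$. It satisfies $\|B_\eps(\zeta)\|\le C|\zeta|^{-2s}$ for $\eps\le|\zeta|\le t/2$, and on $|\zeta|=\eps$ it represents the Euclidean product $A(-\zeta/2)A(\zeta/2)$. As $\eps\to0$ it converges weakly to an even holomorphic function $B_0$ on $0<|\zeta|<t/2$. The coefficient of $\zeta^{-k}$ in $B_0$ is the weak limit of $\Av_{|\zeta|=\eps}\zeta^kB_\eps(\zeta)$.
\end{lem}
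\begin{proof}
Put $B_\eps(-\zeta):=B_\eps(\zeta)$. The hypothesis gives $\|B_\eps(\zeta)\|\le C|\Re\zeta|^{-2s}$. Consider a matrix element between products of fields at distinct times. Near a point of the imaginary axis, rotate the frame by a small angle $\theta$. The outer fields stay time ordered, while $\Re(\e^{\ri\theta}\zeta)$ and $\Re(\e^{-\ri\theta}\eps^2/\zeta)$ are non-zero and have the same sign. So~\eqref{eq:op} in the new frame is holomorphic across the axis. It agrees with the original expression on the Euclidean arcs $|\zeta|=\eps$, hence on both sides of the axis. Lemma~\ref{lem:complex}~(A) gives the stated bound on a dense set of vectors. Convergence for $\Re\zeta\ne0$ follows from strong continuity of $\e^{-b\bar Q}$, and extends by Vitali's theorem. The last claim is Cauchy's theorem.
\end{proof}

\begin{prop}\label{prop:T}
The limit~\eqref{eq:defT} exists in all correlation functions at distinct points. It defines a symmetric form of spin $2$ with the properties in Remark~\ref{rem:OS}~(B). Moreover:
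\begin{itemize}
\item[(A)] $\|\e^{-tQ}T\e^{-tQ}\|\le Ct^{-2}$ and $\|\e^{-t\bar Q}\bar T\e^{-t\bar Q}\|\le Ct^{-2}$.
\item[(B)] $\la\Omega,T\e^{-tQ}T\Omega\ra=1/(2t^4)$.
\item[(C)] $\int|\la\psi,\e^{-tQ}T(\ri u,0)\e^{-tQ}\psi'\ra|^2\,\rd u\le Ct^{-3}\|\psi\|^2\|\psi'\|^2$.
\end{itemize}
\end{prop}
\begin{proof}
Lemma~\ref{lem:split} with $A=J$ gives $B_0(\zeta)=b_{-2}\zeta^{-2}+b_0+O(\zeta^2)$, and shows that~\eqref{eq:defT} converges with $\e^{-tH}T\e^{-tH}=2\pi b_0$. For several insertions we take the limits one at a time in~\eqref{eq:op}. Symmetry and covariance are inherited from $J$.

We claim that $b_{-2}=\e^{-2tH}/4\pi$. Let $X$ be a product of fields $\phi$ away from $x$, and put $V(x,\zeta):=\la\wick{\phi(x-\zeta/2)\phi(x+\zeta/2)}X\ra$. This function is continuous, and
\[
\zeta^2\la J(x-\zeta/2)J(x+\zeta/2)X\ra=\zeta^2\pa^2C_0(\zeta)\la X\ra+\zeta^2(\pa_\zeta^2-\tfrac14\pa_x^2)V .
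\]
Integrate against a test function in $x$ and a radial mollifier supported in $\eps<|\zeta|<2\eps$. After integration by parts the last term tends to zero, by continuity of $V$. Since $\zeta^2\pa^2C_0(\zeta)\to1/4\pi$, the claim follows.

The commutator of $J(\ri u,0)$ and $J(\ri u',0)$ is the jump of $B_0$ across the imaginary axis. On vectors of bounded energy we may take $t$ arbitrarily large, so this commutator is the jump of $1/(4\pi\zeta^2)$ for all $u,u'$. The matrix elements of $J(\ri u,0)$ lie in $L_2(\rd u)$, so there is no zero mode. Hence
\[
J(z,0)=J_+(z)+J_+(-\bar z)^*,\qquad J_+(z)=\frac1{\sqrt{4\pi}}\int_0^\infty\sqrt p\,\e^{zp}a(p)\,\rd p ,
\]
where the $a(p)$ obey the canonical commutation relations and lower $Q$ by $p$. By Lemma~\ref{lem:J}, these operators smeared with $C^\infty_c(0,\infty)$ preserve the vectors with bounded $Q$. Since $Q\ge0$, each such vector is killed by all long products of annihilators with $p>\delta$. Thus these modes form a multiple of the Fock representation, and $Q$ is the sum of their Fock momentum and a non-negative operator. Letting $\delta\to0$ we get $\int p\,a(p)^*a(p)\,\rd p\le Q$. Consequently,
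\[
\int\|J_+(\ri u-t)\psi\|^2\,\rd u+t\,\|J_+(-t)\psi\|^2\le C\la\psi,Q\psi\ra .
\]
The constant term $b_0$ is the normally ordered square, so $T=2\pi(JJ_++J_+^*J)$. We have $J_+(\ri u)\e^{-tQ}=\e^{-tQ/2}J_+(\ri u-t/2)\e^{-tQ/2}$. Items~(A) and~(C) now follow from Lemma~\ref{lem:J}, and Item~(B) from the commutation relations. The statement about $\bar T$ follows by reflection.
\end{proof}

\subsection{Ward identity and the central charge}
\begin{prop}\label{prop:ward}
Inside correlation functions, $\bp T=-\pi\pa\Theta$ and $\pa\bar T=-\pi\bp\Theta$. Let $X$ be a product of fields $\phi,J,T,\bar T$ with a factor of spin $s$ at $x$. Let $v(z)=\varrho(z)(\alpha+\ri\beta(z-x))$, where $\alpha\in\bC$, $\beta\in\bR$, and $\varrho$ is a smooth cutoff equal to one near $x$ and supported in a disc containing no other point of $X$. Then
\begin{equation}\label{eq:ward}
(\alpha\pa_x+\bar\alpha\bp_x+\ri\beta s)\la X\ra=-\int\Big\la\Big(\frac{\bp v}\pi\,T+\frac{\pa\bar v}\pi\,\bar T+(\pa v+\bp\bar v)\,\Theta\Big)(z)\,X\Big\ra\,\rd^2z .
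\end{equation}
\end{prop}
\begin{proof}
See Appendix~\ref{app:ward}.
\end{proof}

\begin{rem}\label{rem:ward}
The function $\pa v+\bp\bar v$ is supported in an annulus and has integral zero. Hence only the gradient of $\la\Theta(z)X\ra$ enters~\eqref{eq:ward}. Now take a sequence of rescaled states. Suppose that $\la T(z)X\ra$ and $\la\bar T(z)X\ra$ converge in $C^1_{\rm loc}$, on a punctured disc around $x$, to a holomorphic function $F$ and an antiholomorphic function $\tilde F$. Then the term with $\Theta$ disappears, and~\eqref{eq:ward} gives two facts:
\begin{itemize}
\item[(A)] The residue of $F$ at $x$ is $\lim\pa_x\la X\ra$, and similarly for $\tilde F$.
\item[(B)] The coefficient of $(z-x)^{-2}$ in $F$, minus that of $(\bar z-\bar x)^{-2}$ in $\tilde F$, is $s\lim\la X\ra$.
\end{itemize}
\end{rem}

We measure the central charge at the unit scale by the rotation invariant observable
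\[
\Gamma(x):=2\Av_{|\zeta|=1}\zeta^4\,T(x-\zeta/2)\,T(x+\zeta/2).
\]
In a state rescaled by $L$, the circle has radius $1/L$. By Lemma~\ref{lem:split}, $\|\e^{-tH}\Gamma\e^{-tH}\|\le C$ for $t>4/L$. Below $K_l$ are the modified Bessel functions. The function $\kappa(t):=t^4K_4(t)/48$ decreases strictly from $\kappa(0)=1$.

\begin{lem}\label{lem:spectral}
There is a probability measure $\nu$ on $[0,\infty)$ such that
\[
\la T(0)T(z)\ra=\frac1{2z^4}\int\kappa(M|z|)\,\nu(\rd M),\qquad
\la\Theta(0)\Theta(z)\ra=\mathrm{const}+\frac1{96\pi^2}\int M^4K_0(M|z|)\,\nu(\rd M).
\]
Moreover, $\nu(\{0\})\le\la\Gamma\ra\le1-\eta_0$, where $\eta_0>0$ depends only on $n$ and on upper bounds for the coefficients of $P$ and for $\|W_k\|_\infty$, $k\le2n$.
\end{lem}
\begin{proof}
The first formula is the K\"all\'en--Lehmann representation for spin $2$, because $\kappa(M|z|)/2z^4=\frac16\pa^4K_0(M|z|)$. The total mass is one by Prop.~\ref{prop:T}~(B). By (S2), $\Theta(z)\Omega$ is a vector, and Prop.~\ref{prop:ward} gives $\bp^2\la T(0)T(z)\ra=\pi^2\pa^2\la\Theta(0)\Theta(z)\ra$. A radial solution of $\pa^2f=0$ which is bounded at infinity is constant. This gives the second formula.

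By Wick's rule, $\la\Theta(0)\Theta(r)\ra=n!\,n^{-2}C_0(r)^n+O(1+C_0(r)^{n-1})$. So for some $r_1<1$, depending only on the stated data, $\la\Theta(0)\Theta(r_1)\ra-\la\Theta(0)\Theta(1)\ra\ge1$. On the other hand $M^4(K_0(Mr_1)-K_0(M))\le C(r_1)(1-\kappa(M))$. Hence $1-\la\Gamma\ra=\int(1-\kappa)\,\rd\nu\ge\eta_0$.
\end{proof}

\subsection{Two insertions among other fields}
The normalized field $\sigma_L$ is not known to obey uniform operator bounds. The following lemma needs only bounds on vectors.

\begin{lem}\label{lem:two}
In a rescaled state, let $X$ be a product of multiples of $\phi$ or $J$ at $x_1,\dots,x_k$, and fix $w\ne x_i$. For a line $\ell$ through $w$ which misses all $x_i$, put $d:=\min(1,\operatorname{dist}(\ell,\{x_i\}))$. Assume, for all such $\ell$, that the part of $X$ on either side of $\ell$ has norm at most $Md^{-p}$ relative to the parallel line at distance $d/2$ on that side. Let $A,A'$ be derivatives of any order of $T$ or $\bar T$; we also allow $A'=1$. If the mutual distances of $z,w,x_1,\dots,x_k$ lie in $[D,R]$, where $D\le1\le R$, then
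\[
|\la A(z)A'(w)X\ra|\le CM^2(R/D)^{C}.
\]
Here $C$ depends only on $k,p,A,A'$. Moreover, this function is uniformly analytic in $z$ off the lines joining $w$ to the $x_i$.
\end{lem}
\begin{proof}
Write $z=w+\rho\e^{\ri\theta_0}$. Let $f(\theta)$ be the correlation function with $A$ at the complex point $(w+\rho\e^{\ri\theta},\bar w+\rho\e^{-\ri\theta})$. By Remark~\ref{rem:OS}~(B) it is holomorphic for $|\theta-\theta_0|<D/(CR)$. Let $\eta>0$ be the distance of $\Re\theta$ from the directions of the lines joining $w$ to the $x_i$. Take as time zero line the line $\ell$ through $w$ in direction $\Re\theta-D\eta/(C'R)$, with $C'$ large. Then $d\ge D\eta/C$. Both real parts of the position of $A$ lie between $D^2\eta/(C''R)$ and $d/4$. Thus $A'$ and $A$ are adjacent in~\eqref{eq:op} and stand between the two vectors of the hypothesis. Prop.~\ref{prop:T}~(A) gives $|f(\theta)|\le CM^2(R/(D\eta))^C$, as well as the uniform analyticity. Lemma~\ref{lem:complex}~(A) removes the factor $\eta^{-C}$.
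\end{proof}

\section{Virasoro symmetry}\label{sec:vir}
In this section the state is clustering. We put $c:=\nu(\{0\})$, so that $0\le c<1$.

\begin{proof}[Proof of Thm.~\ref{thm:A}]
Since $\int|x|^2K_0(M|x|)\,\rd x=8\pi/M^4$, Lemma~\ref{lem:spectral} shows that the left side of~\eqref{eq:sumrule} equals $c$.

Rescale the state by $L\to\infty$. By~\eqref{eq:op} and Prop.~\ref{prop:T}~(A), the correlation functions of $T,\bar T$ are uniformly analytic. A boost turns $L^2T(Lz,L\bar z)$ into $T(z,L^2\bar z)$. Let $\Pi$ be the projection on $\ker\bar Q$ in the original Hilbert space. For $0<\Re z_1<\dots<\Re z_k$ we have, in norm,
\begin{equation}\label{eq:waves}
T(z_1,L^2\bar z_1)\cdots T(z_k,L^2\bar z_k)\Omega\to\e^{-z_1Q}\,\Pi T\,\e^{-(z_2-z_1)Q}\,\Pi T\cdots\Pi T\,\Omega .
\end{equation}
In the same way $\|\bp T(z)\Omega\|\to0$ in the rescaled states. So a limiting correlation function containing $\bp T(z)$ vanishes when a line separates $z$ from the other points. The configuration space is connected, so it vanishes everywhere by analyticity. The same applies to $\pa\bar T$. Hence the limits are holomorphic in the positions of $T$ and antiholomorphic in those of $\bar T$.

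By Prop.~\ref{prop:T}~(A), the poles in $z$ of $T(z)T(w)$ and $T(z)\bar T(w)$ have order at most four. The second product has no pole, since $\pa_w$ annihilates it and would raise the order of a pole. Remark~\ref{rem:ward} then gives the simple and double poles in~\eqref{eq:OPE}.

To find the pole of order four, let $\Psi(z,w)$ be the vector~\eqref{eq:waves} for $k=2$. By Lemma~\ref{lem:complex}~(B), $\xi(w):=\lim_{z\to w}(z-w)^4\Psi(z,w)$ exists in $\Pi\cH$. We have $\xi(w+t)=\e^{-tQ}\xi(w)$. The limit~\eqref{eq:waves} holds as $L\to\infty$ through all values, so it is scale covariant, and $\|\xi(w)\|$ does not depend on $w>0$. Therefore $\xi\in\ker Q\cap\ker\bar Q=\bC\Omega$, and Lemma~\ref{lem:spectral} gives $\xi=(c/2)\Omega$. By analyticity the coefficient of $(z-w)^{-4}$ is $c/2$ in all correlation functions. By the symmetry $z\leftrightarrow w$, the coefficient of $(z-w)^{-3}$ is half its derivative, hence zero.

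The limits vanish as $z\to\infty$, because $\|T(z)\Omega\|=O((\Re z)^{-2})$. So they are determined recursively by their poles, and are the vacuum correlation functions of two commuting Virasoro fields. In particular they do not depend on the ultrafilter. These functions are M\"obius covariant. A Cayley transform therefore turns reflection positivity into positivity of the invariant form on the vacuum module. Thm.~\ref{thm:vir}~(A) gives $c=c_m$.
\end{proof}

\section{Decay of correlations at the critical point}\label{sec:decay}
If the two-point function varies slowly, the normalized gradient of the field has the two-point function of a free current. We first show that this forces the central charge to be at least one. The higher moments of the normalized gradient may diverge, so we use only correlation functions in which it occurs twice.

\subsection{A current forces central charge one}
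\begin{prop}\label{prop:current}
Consider a sequence of states, rescaled by $L_k\to\infty$, and let $j$ be a positive multiple of $J$ in each. Assume that
\begin{equation}\label{eq:current}
\la j(0)j(z)\ra\to z^{-2},\qquad t^2\|j(t)\Omega\|^2\le C\max(1,1/t)\quad\text{for all }t>0 .
\end{equation}
Then there are $s_k\in[1,k]$ such that, along a subsequence,
\[
\lim4s_k^2\la j(-s_k)j(s_k)\ra=1,\qquad\lim4s_k^2\la j(-s_k)\Gamma(0)j(s_k)\ra\ge1 .
\]
\end{prop}
\begin{proof}
\emph{Step 1: choice of the scale.} The limit in~\eqref{eq:current} is holomorphic, so $\|\bar Qj(t)\Omega\|\to0$. Let $0<z<x$ and rescale by a further factor $s\ge1$. Up to a boost and an error which vanishes as $k\to\infty$, the vector $T(z)j(x)\Omega$ becomes
\[
\e^{-s^2z\bar Q}\psi_k,\qquad\psi_k:=\e^{-zQ}\,T\,j(x-z)\Omega .
\]
The $\psi_k$ are bounded. Along a subsequence, their spectral measures for $\bar Q$ converge vaguely to a finite measure $\omega$, for all rational $z,x$. Then $\|s^2\bar Q\e^{-s^2z\bar Q}\psi_k\|^2$ converges to $\int(s^2q)^2\e^{-2s^2zq}\,\omega(\rd q)$, which tends to zero as $s\to\infty$. We rescale by $s_k\to\infty$ slowly enough. Then~\eqref{eq:current} still holds, and by equicontinuity
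\begin{equation}\label{eq:chiral}
\|\bar Qj(x)\Omega\|\to0,\qquad\|\bar Q\,T(z)j(x)\Omega\|\to0\qquad\text{for all }0<z<x .
\end{equation}
We denote the limits of $j(x)\Omega$ and $T(z)j(x)\Omega$ by $\xi(x)$ and $\Psi(z,x)$.

\emph{Step 2: rationality.} For real $y<w<x$ put $F_0:=(x-y)^{-2}$ and
\[
F_1(z):=\lim\la j(y)T(z)j(x)\ra,\qquad F_2(z,w):=\lim\la j(y)T(w)T(z)j(x)\ra .
\]
Every non-real line through $w$ separates $x$ from $y$, so Lemma~\ref{lem:two} applies. Replace $T(z)$ by $\bp T(z)=-[\bar Q,T(z)]$. By~\eqref{eq:chiral} the limits then vanish for $w<\Re z<x$. They also vanish if we replace $T(z)$ by $\bar T(z)$: we may insert $\e^{-b\bar Q}$ on both sides for any $b$, and use Prop.~\ref{prop:T}~(A). By Lemma~\ref{lem:two} these limits vanish in the upper and lower half-planes, and then for all $z\ne x,y,w$.

Thus $F_1,F_2$ are holomorphic in $z$ with polynomial bounds, hence rational. They vanish at infinity, because by~\eqref{eq:chiral} and Prop.~\ref{prop:T}~(C) they are square integrable on a vertical line. Approaching along the real axis, we see that the poles have order at most three at $x,y$ and at most four at $w$. By Remark~\ref{rem:ward}, the simple poles are given by derivatives and the double poles by the spins $1,1,2$. Since $F_2$ is symmetric in $z,w\in(y,x)$, it is jointly rational. By boost invariance and~\eqref{eq:chiral}, $F_i$ is homogeneous of degree $-2-2i$ in all variables.

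\emph{Step 3: the remaining poles.} The vectors $(z-x)^3\Psi(z,x)$ are bounded and converge weakly, as $z\uparrow x$, to a vector $v(x)$. We have $v(x+t)=\e^{-tH}v(x)$, and $\|v(x)\|$ is constant by homogeneity. So $v(x)=v$ is translation invariant. As $\|\xi(t)\|\to0$ for $t\to\infty$, $v$ is orthogonal to all $\xi(t)$. Hence $F_1$ has no triple poles, and
\[
F_1(z)=(z-x)^{-2}(z-y)^{-2}.
\]
By translation invariance and homogeneity, $\la v,\Psi(z,x)\ra=b(z-x)^{-3}$. Letting $z\uparrow x$ gives $b=\|v\|^2\ge0$. This determines the triple poles of $F_2$ at $x$ and $y$.

Let $\gamma(w)$ be the coefficient of $(z-w)^{-4}$ in $F_2$. By Prop.~\ref{prop:T}~(A), $\gamma(w)=\la\xi(w-y),B\xi(x-w)\ra$ for a bounded operator $B$ on the closed span of the $\xi(t)$. The function $\xi$ extends holomorphically to $\Re t>0$ with norm $1/(2\Re t)$, and $t\xi(t)\to0$ weakly as $t\downarrow0$. So the rational function $\gamma$ is bounded at infinity and has no pole at $x$ or $y$. Therefore $\gamma=c_*F_0/2$ for a number $c_*$, and by symmetry there is no triple pole at $w$. All poles are now known, and we obtain
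\begin{multline}\label{eq:F2}
F_2=\frac{c_*}{2(x-y)^2(z-w)^4}+\frac1{(z-w)^2}\Big(\frac1{(z-x)^2(w-y)^2}+\frac1{(z-y)^2(w-x)^2}\Big)\\
+\frac b{(z-x)^3(y-w)^3}+\frac b{(w-x)^3(y-z)^3}\,.
\end{multline}

\emph{Step 4: positivity.} The scalar product $\la\Psi(z',x'),\Psi(z,x)\ra$ equals~\eqref{eq:F2} at $w=-z'$, $y=-x'$. By Lemma~\ref{lem:complex}~(B), $\Psi$ has a Laurent expansion at $z=x$. Let $\Psi_{\rm reg}$ be its regular part, and put
\[
u:=\mathsf D\Psi_{\rm reg}\big|_{z=x}+\tfrac12\xi'''(x),\qquad\mathsf D:=\pa_z-2\pa_x .
\]
For $c_*=1$ and $b=0$, the $F_i$ are the correlation functions of a free current with $T=\frac12\wick{j^2}$. In that case $\Psi=(z-x)^{-2}j(z)\Omega+\frac12\wick{j(z)^2j(x)}\Omega$, and $u=0$. Hence only the deviations from the free case contribute to $\|u\|^2$. The first term with $b$ in~\eqref{eq:F2} has no regular part. Thus, at $z=x=z'=x'=\frac12$,
\[
\|u\|^2=\mathsf D\mathsf D'\Big[\frac{c_*-1}{2(x+x')^2(z+z')^4}+\frac b{(z+x')^3(x+z')^3}\Big]=6(c_*-1)-3b .
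\]
It follows that $c_*\ge1$. For $b=0$ this is the Kac determinant at level three and weight one.

\emph{Step 5: comparison with $\Gamma$.} Let $\eps_k:=1/(s_kL_k)$. For $0<q\le\zeta<1/4$ put
\[
f_k(\zeta,q):=\big\|\e^{-\zeta Q/2-q\bar Q/2}\,T\,\e^{-(1-\zeta/2)Q-(1-q/2)\bar Q}j\,\Omega\big\|^2 .
\]
By~\eqref{eq:chiral}, the second occurrence of $q$ is immaterial in the limit. The norm decreases with the first. Hence, for $x=1$ and $y=-1$,
\[
F_2(\zeta/2,-\zeta/2)=\lim f_k(\zeta,\zeta)\le\lim f_k(\zeta,\eps_k^2/\zeta).
\]
By Lemma~\ref{lem:split} with $A=T$, the right side is holomorphic in a punctured disc and is $O(|\zeta|^{-4})$. By Cauchy's theorem its coefficient of $\zeta^{-4}$ is $\frac12\lim\la j(-1)\Gamma(0)j(1)\ra$. Multiplying by $8\zeta^4$ and letting $\zeta\downarrow0$ gives $c_*\le\lim4\la j(-1)\Gamma(0)j(1)\ra$. Undoing the rescaling by $s_k$ gives the claim.
\end{proof}

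\subsection{Clustering}
\begin{prop}\label{prop:decay}
There is $\eta>0$ such that $\sup_{r\ge1}r^\eta G(r)<\infty$. In particular, $\mu_{a_c}$ is clustering.
\end{prop}
\begin{proof}
The second claim follows from the first by Remark~\ref{rem:quartic}~(D). Suppose that the first fails, and fix $\eta\in(0,1/2)$. For $a>a_c$ the function $G_a$ is decreasing and $\chi(a)<\infty$. So $r^\eta G_a(r)$ attains its maximum over $[1,\infty)$ at some $L=L(a,\eta)$. By Remark~\ref{rem:quartic}~(B), $L\to\infty$ as $a\downarrow a_c$. Rescale $\mu_a$ by $L$ and put $\sigma:=G_a(L)^{-1/2}\phi$. Then
\begin{equation}\label{eq:tangent}
\la\sigma(0)\sigma(r)\ra\le r^{-\eta}\quad\text{for }r\ge1/L,\qquad\text{with equality at }r=1 .
\end{equation}

\emph{Step 1: $\Gamma$ decouples from $\sigma$.} We claim that for fixed $\eta$ and distinct $x,y,w$,
\begin{equation}\label{eq:decouple}
\la(\Gamma(w)-\la\Gamma\ra)\,\sigma(x)\sigma(y)\ra\to0\qquad\text{as }a\downarrow a_c .
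\end{equation}
The function $q(z):=\la\Gamma(0)\Gamma(z)\ra$ is radial and uniformly bounded for $|z|>10/L$. It is subharmonic there, because in~\eqref{eq:op} the Laplacian inserts $4Q\bar Q\ge0$. So $q$ is a bounded convex function of $\log|z|$, and its oscillation on compact subsets of $\bC\setminus\{0\}$ is $O(1/\log L)$. Hence $\|(\Gamma(t)-\Gamma(t'))\Omega\|\to0$ for $t,t'>0$. Since $Q,\bar Q\le H$, this gives $\|\nabla\Gamma(w)\Omega\|\to0$ for $\Re w>0$.

By~\eqref{eq:tangent} and Remark~\ref{rem:quartic}~(B), the left side of~\eqref{eq:decouple} is uniformly analytic in $w\ne x,y$. Its gradient tends to zero when a line separates $w$ from $x,y$. Thus its limit does not depend on $w$. This limit is bounded by a multiple of the norm of $\sigma(x)\sigma(y)-\la\sigma(x)\sigma(y)\ra$ relative to a separating line at distance one from $w$. By Remark~\ref{rem:quartic}~(B) this norm is $O(|w|^{-\eta})$. Letting $w\to\infty$ proves~\eqref{eq:decouple}. For $w=0$ and $\Re y<0<\Re x$ the convergence is locally uniform, with all derivatives in $x,y$.

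\emph{Step 2: the gradient is a current.} In the original units, $G_a(r)=\int K_0(Mr)\,\rho(\rd M)$, where $\rho\ge0$ has total mass $1/2\pi$ by (S2). Hence
\[
g(r):=-rG_a'(r)=\int MrK_1(Mr)\,\rho(\rd M)
\]
is decreasing and at most $1/2\pi$. By~\eqref{eq:tangent}, $g(L)=\eta G_a(L)$. The convex function $t\mapsto(G_a(L\e^{-t})-G_a(L))/g(L)$ lies between $t$ and $(\e^{\eta t}-1)/\eta$ for $t\le\log L$. So its derivative $g(L\e^{-t})/g(L)$ tends to one as $\eta\to0$ and $L\to\infty$.

For $2/L\le r\le1$ we have
\[
g(Lr)\log2\le G_a(Lr/2)-G_a(L)\le\big((2/r)^\eta-1\big)G_a(L)\le2g(L)/r .
\]
For $r<2/L$ the bound $g(Lr)\le g(L)/r$ holds once $L$ is large, since then $g(L)\ge\eta G_a(1)L^{-\eta}\ge1/L$. Put $j:=(2/g(L))^{1/2}J$ in the rescaled state. Then
\[
z^2\la j(0)j(z)\ra=\frac1{2g(L)}\int(ML|z|)^2K_2(ML|z|)\,\rho(\rd M).
\]
The convergence $g(Lr)/g(L)\to1$ for all $r$ means that $\rho/g(L)$, in the variable $ML$ and damped by any decaying exponential, converges to the unit mass at zero. Also $t^2K_2(t)\to2$ as $t\to0$, and $t^2K_2(t)\le CtK_1(t/2)$. Thus~\eqref{eq:current} holds if $\eta_k\to0$ and $a_k$ is close enough to $a_c$.

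\emph{Step 3: conclusion.} By~\eqref{eq:decouple} we may also require that $|\la j(-s)(\Gamma(0)-\la\Gamma\ra)j(s)\ra|\le k^{-3}$ for $1\le s\le k$. Prop.~\ref{prop:current} then gives $\limsup\la\Gamma\ra\ge1$. But $\la\Gamma\ra\le1-\eta_0$ uniformly for $a$ near $a_c$, by Lemma~\ref{lem:spectral} and Remark~\ref{rem:quartic}~(A). This is a contradiction.
\end{proof}

\section{Scaling limit of the critical field}\label{sec:scaling}
From now on the state is $\mu_{a_c}$. Thm.~\ref{thm:A} applies to it, with central charge $c_m$. Put $G_L(r):=G(Lr)/G(L)$ and fix an irrational $\beta\in(2,3)$.

\begin{dfn}
A sequence $L_k\to\infty$ is \emph{admissible} if $G_{L_k}(r)\le Cr^{-\beta}$ for all $k$ and all $r\le1$.
\end{dfn}

We first study limits along an admissible sequence, and then show that every sequence is admissible. We write $\sigma$ for $\sigma_{L_k}$. By Remark~\ref{rem:quartic}~(B), products of $\sigma$ satisfy the hypotheses of Remark~\ref{rem:OS}~(C) and Lemma~\ref{lem:two}.

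\subsection{Virasoro module generated by the field}
\begin{lem}\label{lem:rational}
Let $X=\sigma(x_1)\cdots\sigma(x_N)$. Let $z_1,\dots,z_k,w_1,\dots,w_l$ be distinct points lying in a closed strip, of any direction, which misses all $x_i$. Then
\[
F:=\lim\la T(z_1)\cdots T(z_k)\bar T(w_1)\cdots\bar T(w_l)X\ra
\]
is given by a single rational function of $z_i,\bar w_i$. In each set of variables these functions form a Virasoro family with central charge $c_m$, in which all null fields vanish. Moreover, $F=O(z_1^{-4})$ as $z_1\to\infty$.
\end{lem}
\begin{proof}
Choose a frame with $\Re x_i>1$. Lemma~\ref{lem:two}, applied to $X^*X$, shows that the vector $\Psi(z):=\lim(T(z)X)\Omega$ exists for $\Re z>0$, $z\ne x_i$. For $\Re z\ge1/2$ its norm is bounded by a power of $|z|+\max_i|z-x_i|^{-1}$. The same holds for derivatives of $T$.

We claim that $\Psi$ is holomorphic. It suffices to show that $\la\bp T(z)\bp T(w)X^*X\ra\to0$. Fix $w$. For distant $z$ this follows from the Schwarz inequality, since $\|\bp T(z)\Omega\|\to0$ and the other vector is bounded by Lemma~\ref{lem:two}. By the same lemma it extends to each of the unbounded sectors of uniform analyticity, and by equicontinuity to their boundaries.

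Now put all points except $z_1$ in the left half-plane. For $\Re z_1>0$, the limit is the scalar product of $\Psi(z_1)$ with a fixed vector. For $\Re z_1<1$, it is the scalar product of $\lim X\Omega$ with a vector built from $T,\bar T$ alone. These last vectors are known from Thm.~\ref{thm:A}. They satisfy~\eqref{eq:OPE} and vanish if they contain a null field. After multiplication by $z_1^2$ they stay bounded and tend weakly to zero as $z_1\to-\infty$. Hence $F$ is rational in $z_1$ and is $o(z_1^{-2})$, and its pole orders at the $x_i$ are bounded independently of $k,l$. The same holds in each variable, so $F$ is jointly rational, and the listed identities hold identically.

The set of configurations in the statement is connected: shrink the points inside their strip and move the resulting small cluster. On this set the correlation functions are uniformly analytic by~\eqref{eq:op}. So the limit equals the rational function on all of it.

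Finally, the functions $\prod_iu_i^{-4}F(1/u_1,\dots,1/u_k)$ form a Virasoro family with vanishing null fields and at most simple poles at $u_i=0$. The generating vector of the module at $0$ is therefore annihilated by $L_0$. By Thm.~\ref{thm:vir}~(B) it is annihilated by $L_{-1}$, so there is no pole. This means $F=O(z_1^{-4})$.
\end{proof}

For $x>0$ let $\xi(x):=\lim\sigma(x)\Omega$. The scalar products of the vectors $\lim T(z_1)\cdots\bar T(w_l)\sigma(x)\Omega$ are the functions $F$ for $X=\sigma(-x)\sigma(x)$. By Lemma~\ref{lem:complex}~(B) these vectors extend meromorphically to the right half-plane. Iterated residues at $x$ define $u\xi(x)$ for each polynomial $u$ in the generators $L_p,\bar L_p$. Such a vector vanishes exactly when the family $uF$ vanishes. So these vectors form a module for two commuting Virasoro algebras, to which Thm.~\ref{thm:vir}~(B) applies. The modules at different $x$ are identified by $\e^{-tH}$. Remark~\ref{rem:ward} gives $L_0\xi=\bar L_0\xi$, and shows that $L_{-1},\bar L_{-1}$ act as $\pa_x,\bp_x$.

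\begin{lem}\label{lem:sum}
There is a finite decomposition $\xi=\sum_i\xi_i$ with $L_0\xi_i=\bar L_0\xi_i=h_i\xi_i$ and distinct $h_i\in\cK_m+\bN_0$. Moreover, $\la\xi_i(x),\xi_{i'}(x)\ra=C_{ii'}\,x^{-2h_i-2h_{i'}}$ with $C_{ii}>0$.
\end{lem}
\begin{proof}
The decomposition follows from Thm.~\ref{thm:vir}~(B) and $L_0\xi=\bar L_0\xi$. Insert $zT(z)$ in the scalar product. By Lemma~\ref{lem:rational} its residues at $x$ and $-x$ add up to zero. Adding the corresponding identity for $\bar T$, we find that $x\frac{\rd}{\rd x}+2h_i+2h_{i'}$ annihilates the scalar product.
\end{proof}

\subsection{Scale invariance}
\begin{prop}\label{prop:power}
Every sequence $L_k\to\infty$ is admissible. There is $h\in(0,1/2]$ such that $G_L(r)\to r^{-4h}$ as $L\to\infty$.
\end{prop}
\begin{proof}
Let $E$ be the finite set of numbers $2h'+2h''<\beta$ with $h',h''\in\cK_m+\bN_0$. By Lemma~\ref{lem:sum}, every limit $G_\infty$ along an admissible sequence is a linear combination of powers with rational exponents. Admissibility bounds these exponents by $\beta$. So $G_\infty$ is a combination of $r^{-\alpha}$, $\alpha\in E$. It is non-negative and $G_\infty(1)=1$, hence $r^\beta G_\infty(r)\to\infty$ as $r\to\infty$.

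Call $L\ge1$ a \emph{record} if $r^\beta G(r)\le L^\beta G(L)$ for $1\le r\le L$. Since $\chi(a_c)=\infty$, there are arbitrarily large records. Since $G$ has only a logarithmic singularity at zero, a diverging sequence of records is admissible. Suppose that there were records $L_k\to\infty$ with no record in $[2L_k,kL_k]$. Then the limit would satisfy $r^\beta G_\infty(r)\le2^\beta$ for all $r$, which is impossible. So every large $L$ lies within a bounded factor below a record. As $G$ is decreasing, every sequence is admissible.

Let $\alpha_0$ be the smallest exponent which occurs in some limit. Define coefficients $a_\alpha(L)$ by the Vandermonde system $\sum_{\alpha\in E}a_\alpha(L)2^{-i\alpha}=G_L(2^i)$, $0\le i<|E|$. Put
\[
d(L):=|a_{\alpha_0}(L)|^{-1}\sum_{\alpha\ne\alpha_0}|a_\alpha(L)| .
\]
Replacing $L_k$ by $\lambda L_k$ replaces $G_\infty(r)$ by $G_\infty(\lambda r)/G_\infty(\lambda)$. Taking $\lambda$ large shows that $\liminf d(L)=0$. Let $\delta>0$ be a lower bound for the gaps in $E$. No exponent below $\alpha_0$ occurs in a limit. By compactness, it follows that
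\[
d(\lambda L)\le\lambda^{-\delta}d(L)+o(1)\qquad\text{as }L\to\infty,
\]
uniformly for $1\le\lambda\le2$ and $d(L)\le1$. Iterating from a large $L$ with small $d(L)$ gives $d(L)\to0$. Thus $G_L(r)\to r^{-\alpha_0}$, and $G(r)=r^{-\alpha_0+o(1)}$. Prop.~\ref{prop:decay} gives $\alpha_0>0$, and $\chi(a_c)=\infty$ gives $\alpha_0\le2$. Put $h:=\alpha_0/4$.
\end{proof}

\subsection{Conformal invariance}
\begin{prop}\label{prop:conf}
One has $h\in\cK_m$ and $m\ge3$. The pointwise limits $S_k$ of the Schwinger functions of $\sigma$ satisfy~\eqref{eq:mob} and~\eqref{eq:confward}.
\end{prop}
\begin{proof}
We have $\|\xi(x)\|^2=(2x)^{-4h}$. In Lemma~\ref{lem:sum} the largest $h_i$ dominates as $x\to0$, and the smallest dominates as $x\to\infty$. So there is only one term, and $L_0\xi=\bar L_0\xi=h\xi$. For $p\ge1$ the vector $L_p\xi$ has negative weight and therefore vanishes. Since $0<h<1$, we get $h\in\cK_m$. As $\cK_2=\{0\}$, it follows that $m\ge3$.

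Suppose that $x_1,\dots,x_k$ are in strictly convex position. Each $x_i$ is then separated from the others by a line. So the poles of $\lim\la T(z)X\ra$ can be read off from the vectors $L_p\xi$, and they are those in~\eqref{eq:confward}. Both sides of~\eqref{eq:confward} are rational and vanish at infinity, hence they agree. By~\eqref{eq:op} and Remark~\ref{rem:OS}~(C), both sides are real-analytic in $(z,x_1,\dots,x_k)$. Thus they agree for all distinct points.

The decay $O(z^{-4})$ from Lemma~\ref{lem:rational} now gives
\[
\sum_i\big(x_i^{p+1}\pa_{x_i}+(p+1)h\,x_i^p\big)S_k=0,\qquad p=-1,0,1 .
\]
These identities and their conjugates are the infinitesimal form of~\eqref{eq:mob}. We integrate them along a path of M\"obius maps from the identity to $f$. The path can be chosen so that no $x_i$ is sent to infinity, since this is a condition of real codimension two.
\end{proof}

\subsection{Non-Gaussianity and tightness}
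\begin{prop}\label{prop:nongauss}
In every limit the truncated four-point function is not identically zero, and $h\le1/4$. The laws of $\sigma_L$ are tight, and the moments of their accumulation points are given by the limits $S_k$.
\end{prop}
\begin{proof}
Let $\psi:=\lim\big(\sigma(1)\sigma(2)-\la\sigma(1)\sigma(2)\ra\big)\Omega$. If the truncated four-point function vanishes, analytic continuation gives $\la\psi,\e^{-b\bar Q}\psi\ra=O(b^{-4h})$ as $b\to\infty$. On the other hand, $\lim T(1)\Omega$ is invariant under $\e^{-b\bar Q}$. By~\eqref{eq:confward} and $h>0$, it is not orthogonal to $\psi$. This is a contradiction.

By Prop.~\ref{prop:power} and monotonicity, for each $\delta>0$ we have $G_L(r)\le C_\delta\max(r^{-4h-\delta},r^{-4h+\delta})$ whenever $L,Lr\ge1$. Suppose that $h>1/4$. By Remark~\ref{rem:quartic}~(B), the truncated four-point function of $\sigma_L$ at distinct points is bounded by
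\[
6L^2G(L)^2\int\prod_{i=1}^4G_L(|x_i-y|)\,\rd y\le L^{2-8h+o(1)}\to0 .
\]
We have just excluded this. So $h\le1/4$, and $G_L(r)\le C\max(r^{-3/2},1)$ for all $r>0$ and $L\ge1$. This bound is locally integrable. By Remark~\ref{rem:quartic}~(B), the variables $\sigma_L(f)$ obey Gaussian moment bounds in terms of a Schwartz norm of $f$, uniformly in $L$. Tightness follows, and the moments converge by dominated convergence.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:ward}}\label{app:ward}
First let $X=\phi(x_1)\cdots\phi(x_k)$. Put $S(y,y'):=\la\phi(y)\phi(y')X\ra$ and $u_l(y):=\la\wick{U^{(l)}(\phi(y))}X\ra$. Let $\varrho_\eps$ be a radial mollifier supported in $\eps<|\zeta|<2\eps$. Define a distribution in $z$ by
\[
t_\eps(z):=-2\pi\int\varrho_\eps(\zeta)\,(\pa_y\pa_{y'}S)(z-\zeta/2,z+\zeta/2)\,\rd^2\zeta .
\]
By Lemma~\ref{lem:split} it converges locally boundedly to $\la T(z)X\ra$ away from the $x_i$. By symmetry of $S$,
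\[
\bp t_\eps(z)=-\pi\int\varrho_\eps(\zeta)\,(\pa_{y'}\Delta_yS)(z-\zeta/2,z+\zeta/2)\,\rd^2\zeta .
\]
For $y\ne y'$, property (S3) and Wick's rule give
\[
\Delta_yS=\la\wick{U'(\phi(y))\phi(y')}X\ra+C_0(y'-y)\,u_2(y)-\sum_i\delta(y-x_i)\la\phi(y')X_i\ra .
\]
We consider the three terms in turn.

The function $\la\wick{\phi(y_1)\cdots\phi(y_l)}X\ra$ is symmetric. By Lemma~\ref{lem:C1} it is a sum of $C^1$ functions multiplied by factors $C_0(y_a-x_i)$, in which each $x_i$ occurs at most once. Hence $\pa_{y'}$ of the first term converges in $L_{1,\rm loc}$ as $\zeta\to0$. By the chain rule its limit is $\pa u_0$.

Next, $\pa C_0(\zeta)$ is a radial function times $1/\zeta$, and is asymptotic to $-1/(4\pi\zeta)$. So the integrals of $\varrho_\eps\pa C_0$ against $1$ and $\bar\zeta$ vanish, and its integral against $\zeta$ tends to $-1/4\pi$. Therefore $\int\varrho_\eps(\zeta)\pa C_0(\zeta)u_2(z-\zeta/2)\,\rd^2\zeta\to\pa u_2/8\pi$ as a distribution.

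The third term contributes $-\sum_i\delta(z-x_i)\pa_{x_i}\la X\ra$. Altogether,
\[
\bp t_\eps\to-\pi\,\pa\la\Theta(z)X\ra+\pi\sum_i\delta(z-x_i)\,\pa_{x_i}\la X\ra .
\]
This gives $\bp T=-\pi\pa\Theta$. Testing with $v\in C_c^\infty$ which is holomorphic near each $x_i$, we get
\[
\sum_iv(x_i)\,\pa_{x_i}\la X\ra=-\int\Big(\frac{\bp v}\pi\la T(z)X\ra+\pa v\,\la\Theta(z)X\ra\Big)\rd^2z .
\]
Adding the complex conjugate gives~\eqref{eq:ward} for products of $\phi$.

Keep $v$ fixed. Near each point it generates a Euclidean motion. We may therefore differentiate in the $x_i$ and form the averages in~\eqref{eq:defT}; the spin term comes from $\pa v=\ri\beta$. It remains to pass to the limit in~\eqref{eq:defT}. The terms with $T$ and $\bar T$ converge by Prop.~\ref{prop:T}. The term with $\Theta$ depends only on the gradient of $\la\Theta(z)X\ra$ on an annulus. By the conservation law this gradient converges as well, and its limit defines $\la\Theta(z)X\ra$ up to an irrelevant constant.\qed

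\end{document}
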